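# Euler equations with shocks for a chain of oscillators with Kac exchanges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of anharmonic oscillators perturbed by long-range random exchanges that conserve volume, momentum and energy. The exchange rate per oscillator is bounded and may tend to zero. For initial data of small total variation, we prove that in the hyperbolic scaling the conserved quantities converge to the vanishing viscosity solution of the full Euler system. The convergence holds on arbitrary time intervals, in particular after shocks have formed.

## 1 Model and results

### 1.1 Introduction

Consider a chain of oscillators with stretches $r_i$, momenta $p_i$ and Hamiltonian
$$\mathcal H=\sum_i e_i,\qquad e_i=\tfrac12p_i^2+V(r_i).$$
On space and time scales of order $N$, volume, momentum and energy are expected to follow the Euler equations of gas dynamics. Once a conservative noise is added, this can be proved by the relative entropy method: see [10] for a gas and [2] for the chain. That method needs a smooth solution, and smooth solutions generally end in shocks. Deriving the Euler system beyond that time is a long-standing problem in the theory of hydrodynamic limits.

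For a single conservation law, attractive particle systems are known to select the entropy solution [11]. For systems, the main tool is the stochastic compensated compactness of Fritz and Tóth [7], in which a noise accelerated by a diverging factor supplies a vanishing viscosity. It was applied to the Leroux system in [7], and to the isothermal chain by Fritz [5] and by Marchesani and Olla [9]. It gives weak solutions along subsequences, and it relies on the large family of entropies available for two equations. To our knowledge, no limit with shocks has been obtained for the chain when the energy is also conserved.

In this paper we prove such a limit, for a noise of Kac type. We take two ideas from Fernandez Montero [4]. First, conservative exchanges with long range and bounded rate make a chain locally mean field, so that the oscillators of a mesoscopic box can be treated as independent. Second, the macroscopic equation can then be closed by an equipartition identity, obtained by differentiating the product of position and velocity. In [4] these ideas give a Vlasov limit, and energy diffusion for potentials that are homogeneous of degree two.

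Here we differentiate $p_i\psi(r_i)$ for a whole family of functions $\psi$. The resulting identities are those of Stein's method [12] for the Gibbs measure. They yield the equation of state of a general convex potential, with a rate. This is a quantitative counterpart, for our noise, of the characterization of Gibbs states by Fritz, Funaki and Lebowitz [6]. The coupling of trajectories in [4] has an error that grows exponentially in time. We replace it by the entropy production method of [8] and by the stability theorem of Bianchini and Bressan [1].

### 1.2 Model and notations

The chain is a ring of $n=KN$ sites, where $K$ is a fixed even integer. Site $i$ has macroscopic position $i/N\in I=[-K/2,K/2)$. Let $\sigma^r_{i,j}$ exchange $r_i$ with $r_j$, and let $\sigma^p_{i,j}$ exchange $p_i$ with $p_j$. Given a rate $\gamma\in(0,1]$ and an integer range $R$, both depending on $N$, the generator is $\mathcal L=\mathcal A+\mathcal S$, where
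$$\mathcal A=\sum_i (p_i-p_{i-1})\partial_{r_i}+\big(V'(r_{i+1})-V'(r_i)\big)\partial_{p_i},$$
$$\mathcal SF=\frac\gamma R\sum_i\sum_{k=1}^R\big(F\circ\sigma^r_{i,i+k}+F\circ\sigma^p_{i,i+k}-2F\big).$$
The quantities $\xi_i=(r_i,p_i,e_i)$ satisfy
$$\mathcal L\xi_i=J_{i-1}-J_i+\frac\gamma R\sum_{|k|\le R}(\xi_{i+k}-\xi_i),\qquad J_i=-\big(p_i,\,V'(r_{i+1}),\,p_iV'(r_{i+1})\big).\tag{1}$$
On the macroscopic scale, the exchanges produce the viscosity
$$\varepsilon=\frac{\gamma}{NR}\sum_{k=1}^Rk^2\asymp\frac{\gamma R^2}{N}.$$

For $P,v\in\mathbb R$ and $\Theta>0$, let $\nu_{P,v,\Theta}$ be the probability measure with density proportional to
$$\exp\Big(-\frac{(p-v)^2/2+V(r)-Pr}{\Theta}\Big),$$
and let $\Xi(P,v,\Theta)$ be the mean of $\xi$ under it. Under (H1) below, this is a regular exponential family. Hence $\Xi$ is a diffeomorphism onto the open convex set
$$\mathcal U=\{(\bar r,v,\bar e):\ \bar e>v^2/2+V(\bar r)\},$$
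see [3, Chapter 3]. The tension $\tau(u)$ is the component $P$ of $\Xi^{-1}(u)$. The Euler system is
$$\partial_tu+\partial_xf(u)=0,\qquad f(u)=-\big(v,\,\tau(u),\,v\tau(u)\big).\tag{2}$$

The tension depends only on $\bar r$ and on the internal energy $\iota=\bar e-v^2/2$. The eigenvalues of $Df$ are $0$ and $\pm(\tau_{\bar r}+\tau\tau_\iota)^{1/2}$. The thermodynamic entropy, as a function of $(\bar r,\iota)$, has gradient $(-\tau/\Theta,1/\Theta)$ and a negative definite Hessian. On the vector $(1,\tau)$ this Hessian takes the value $-(\tau_{\bar r}+\tau\tau_\iota)/\Theta$. So (2) is strictly hyperbolic.

Fix $u_*\in\mathcal U$ and a closed ball $\mathcal O\subset\mathcal U$ centered at $u_*$. We compare the chain with the viscous system on the line,
$$\partial_tu^\varepsilon+\partial_xf(u^\varepsilon)=\varepsilon\,\partial_x^2u^\varepsilon.\tag{3}$$

### 1.3 Results

We work under the following hypotheses.

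**(H1)** $V$ is smooth, $V(0)=V'(0)=0$, and $V''$ is bounded above and below by positive constants.

**(H2)** The profile $u_0:\mathbb R\to\mathcal U$ is right-continuous, equals $u_*$ outside an interval $[-a,a]$, and has total variation at most $\delta$. At time $0$ the sites are independent, and site $i$ has the Gibbs law with mean $u_0(i/N)$.

**(H3)** As $N\to\infty$, we have $\varepsilon\to0$ and $N\gamma^6\varepsilon^{24}\to\infty$.

Hypothesis (H3) holds if $\gamma=1$ and $R\asymp N^{b}$ with $23/48<b<1/2$. It also holds if $R\asymp N^{1/2}$ and $\gamma=N^{-b}$ with $0<b<1/30$. In the second case the noise disappears on microscopic scales.

The constant $\delta$ comes from the following published result.

**Proposition 1** (Bianchini and Bressan [1, Theorem 1]). *There are $\delta_0>0$ and $C_0\ge1$ with the following properties. Let $\bar u,\bar u'$ have limit $u_*$ at $-\infty$ and total variation less than $\delta_0$. For every $\varepsilon>0$, the system (3) with datum $\bar u$ has a unique global solution $S^\varepsilon_t\bar u$, and*
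$$\mathrm{TV}(S_t^\varepsilon\bar u)\le C_0\mathrm{TV}(\bar u),\qquad \|S_t^\varepsilon\bar u-S_t^\varepsilon\bar u'\|_{L^1}\le C_0\|\bar u-\bar u'\|_{L^1}.$$
*As $\varepsilon\to0$, $S_t^\varepsilon\bar u$ converges in $L^1_{loc}$ to a weak solution $S_t\bar u$ of (2). This solution is Lipschitz in time for the $L^1$ distance and satisfies Liu's admissibility condition.*

When each characteristic field is genuinely nonlinear or linearly degenerate, $S_t\bar u$ is also the limit of the Glimm and front tracking schemes [1]. We decrease $\delta_0$ so that $C_0\delta_0$ is less than half the radius of $\mathcal O$, and we set $\delta=\delta_0/(2C_0)$. We write $u^\varepsilon(t)=S_t^\varepsilon u_0$ and $u(t)=S_tu_0$.

Let $\theta\ge0$ be smooth and even, with support in $[-1,1]$ and integral one. Set $h=N^{-1/4}$ and $\theta_h=h^{-1}\theta(\cdot/h)$. Define the $K$-periodic fields
$$\xi^N(t,x)=\xi_{\lfloor Nx\rfloor}(Nt),\qquad U(t,\cdot)=\theta_h*\xi^N(t,\cdot),$$
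and the error parameter $\eta=\gamma^{-3/2}\varepsilon^{-1}N^{-1/4}$.

**Theorem 1.** *Assume (H1)–(H3). For every $T>0$ there is $K_0$ such that the following holds when $K\ge K_0$. For every continuous $K$-periodic function $\varphi$,*
$$\sup_{t\le T}\Big|\frac1N\sum_i\varphi\Big(\frac iN\Big)\xi_i(Nt)-\int_I\varphi(x)\,u(t,x)\,dx\Big|\longrightarrow0\quad\text{in probability}.\tag{4}$$
*Moreover there are $c,C>0$ such that, for $N$ large and $0<\zeta\le c\varepsilon^5$,*
$$\mathbb P\Big(\|U-u^\varepsilon\|_{L^{4/3}([0,T]\times I)}>C\varepsilon^{-5/4}\zeta\Big)\le C\,\frac{\eta+e^{-1/\varepsilon}}{\zeta}.\tag{5}$$

The condition on $K$ only prevents the waves from going around the ring. Since $\delta$ does not depend on $T$, the theorem covers the formation and the interaction of shocks, rarefactions and contact discontinuities.

Compared with [5, 7, 9], we treat three conservation laws, the whole sequence converges to a specified solution, and the noise is not accelerated. Those works allow large data and a viscosity down to almost $N^{-1/2}$, so Theorem 1 does not contain them. As in those works, our microscopic viscosity $\varepsilon N$ diverges. We prove nothing for a noise of fixed range and fixed rate.

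There are two main difficulties. The first is that $\partial_xu^\varepsilon$ has size $1/\varepsilon$ in a shock, so that Gronwall's lemma loses a factor $e^{C/\varepsilon}$. We use the linearization of Proposition 1 instead, which loses only powers of $\varepsilon$ but requires local equilibrium with a polynomial rate. The second is that conservation laws and entropy do not prevent energy from accumulating on a few oscillators. We exclude this with a second use of equipartition.

Theorem 1 is proved in Section 2. The estimates on (3) are in Section 3, the bound on large energies is in Section 4, and Stein's equation is solved in Appendix A.

## 2 Hydrodynamic limit

Constants $c,C$ may change from line to line and never depend on $N,\gamma,R$. We always take $N$ large. Set $\ell=hN$ and $M=\gamma^{-3/2}\varepsilon^{-1/2}$, so that $\eta=Mh\varepsilon^{-1/2}$. Hypothesis (H3) gives
$$R\le\ell,\qquad\gamma^2R\to\infty,\qquad M\ell^{-1/2}\le\eta,\qquad\eta\,\varepsilon^{-5}\to0.\tag{6}$$
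The energy $\mathcal H$ is conserved, and all moments of $\mathcal H/N$ are bounded. This justifies our uses of Dynkin's formula.

The mesoscopic box around $x$ is described by the weights
$$\theta_i(x)=\int_{i/N}^{(i+1)/N}\theta_h(x-y)\,dy,$$
extended periodically. They sum to one and are at most $C/\ell$. We write $\langle g\rangle=\sum_i\theta_i(x)g_i$, so that $U=\langle\xi\rangle$ at microscopic time $Nt$. From now on, $v$, $P$ and $\Theta$ denote the empirical quantities
$$v=\langle p\rangle,\qquad P=\langle V'(r)\rangle,\qquad\Theta=\langle p^2\rangle-v^2.$$

Let $\mu_s$ be the density of the chain at microscopic time $s$. Let $\bar\mu$ be its average over $s\in[0,NT+1]$ and over the translations of the ring. Let $\bar{\mathbb E}$ be the expectation, further averaged over $s\in[0,NT]$ and $x\in I$.

A function $X_x$ of the configuration, built from the weights $\theta_i(x)$, is called *negligible* if $\sup_x\bar\mu(|X_x|)\le C\eta$. By translation covariance we then have $\bar{\mathbb E}|X|\le C\eta$, even if $X$ is evaluated at time $s+s'$ with $s'\in[0,1]$.

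We first state the lemmas needed for the theorem. The first one controls large energies.

**Lemma 1.** *We have $\bar\mu(e_0^2)\le CM^2$.*

The second one expresses the local mean field structure.

**Definition 1.** An *odd sum* is a function $Q=\sum_\alpha w_\alpha g_\alpha$, with deterministic weights $w_\alpha\ge0$, such that:

1. $g_\alpha$ depends on a set $A_\alpha$ of at most four sites, and $|g_\alpha|\le C\sum_{i\in A_\alpha}(1+e_i)$;
2. $g_\alpha\circ\sigma_\alpha=-g_\alpha$ for an exchange $\sigma_\alpha$ between two sites of $A_\alpha$ at distance at most $3\ell$;
3. $\sum_\alpha w_\alpha\le C$, and $\sum_{\alpha:\,i\in A_\alpha}w_\alpha\le C/\ell$ for each site $i$.

**Lemma 2.** *Every odd sum satisfies $\bar\mu(|Q|)\le C\eta$.*

The next two lemmas close the equation. For $\psi\in C^2(\mathbb R)$, set
$$\|\psi\|=|\psi(0)|+\sup_r|\psi'(r)|+\sup_r\frac{|\psi''(r)|}{1+|r|},\qquad \mathcal V[\psi]=\Theta\langle\psi'(r)\rangle-\big\langle(V'(r)-P)\psi(r)\big\rangle.$$

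**Lemma 3** (Equipartition). *We have $\bar{\mathbb E}\big[|\mathcal V[\psi]|\,\mathbf 1_{U\in\mathcal O}\big]\le C\eta\|\psi\|$.*

**Lemma 4** (Equation of state). *The function $\mathcal E=|P-\tau(U)|\,\mathbf 1_{U\in\mathcal O}$ satisfies $\bar{\mathbb E}[\mathcal E]\le C\eta$.*

The last lemma is deterministic. Put $B=Df(u^\varepsilon)$ and $I'=[-3K/4,3K/4]$.

**Lemma 5.** *There is $K_0$ such that, for $K\ge K_0$, $\varepsilon\le1$ and $t\le T$, the following holds.*

*(a) For $|x|\ge K/4$, we have $|u^\varepsilon(t,x)-u_*|\le Ce^{-1/\varepsilon}$.*

*(b) Let $w$ be a bounded solution of $\partial_tw+\partial_x(Bw)=\varepsilon\partial_x^2w+\partial_xg$. Suppose that $|w(0,\cdot)|\le g_0$ and $|g|\le g_1$, where $g_0,g_1$ are bounded and $K$-periodic in $x$. Then*
$$\begin{aligned}\|w\|_{L^{4/3}([0,t]\times I)}\le{}& C\varepsilon^{-5/4}\big(\|w(0)\|_{L^1(I')}+\|g\|_{L^1([0,t]\times I')}\big)\\&+Ce^{-1/\varepsilon}\big(\|g_0\|_{L^1(I)}+\|g_1\|_{L^1([0,T]\times I)}\big).\end{aligned}$$

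### 2.1 Proof of Theorem 1

Space-time norms without a specified domain are taken on $[0,T]\times I$.

*Step 1: The equation for the local averages.* Define $J^N$ in the same way as $\xi^N$, and let $b=N\mathbf 1_{[0,1/N]}$. A second difference of step $d$ equals $d^2\partial_x^2$ composed with convolution by the triangular probability density on $[-d,d]$. Hence (1) gives
$$d\xi^N=-\partial_x(b*J^N)\,dt+\varepsilon\,\partial_x^2(\kappa*\xi^N)\,dt+d\mathcal M^N,\tag{7}$$
where $\kappa$ is an even probability density supported in $[-R/N,R/N]$ and $\mathcal M^N$ is a martingale. Convolving with $\theta_h$, we obtain
$$dU+\partial_x(\hat J+E)\,dt=\varepsilon\,\partial_x^2U\,dt+d(\theta_h*\mathcal M^N),$$
with $\hat J=-(v,P,vP)$ and
$$E=\big(\langle J\rangle-\hat J\big)+(b*\theta_h-\theta_h)*J^N-\varepsilon\,\partial_x(\kappa*\theta_h-\theta_h)*\xi^N.$$

The nonzero components of $\hat J-\langle J\rangle$ are the odd sums
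$$\sum_i\theta_i\big(V'(r_{i+1})-V'(r_i)\big),\qquad\sum_{i,j}\theta_i\theta_j\,p_i\big(V'(r_{i+1})-V'(r_j)\big).$$
The $L^1(I)$ norms of $J^N$ and $\xi^N$ are at most $C(1+\mathcal H/N)$. Lemma 2 and Taylor's formula therefore give
$$\mathbb E\|E\|_{L^1}\le C\Big(\eta+\frac1{Nh}+\frac{\varepsilon R^2}{N^2h^3}\Big)\le C\eta.\tag{8}$$

*Step 2: The martingale.* Let
$$Z(t)=\int_0^te^{\varepsilon(t-t')\partial_x^2}\,d(\theta_h*\mathcal M^N)(t').$$
An exchange between $i$ and $j$ changes $U$ by $\theta_i-\theta_j$ times a vector of size at most $C(1+e_i+e_j)$. For $|i-j|\le R$, we can write $\theta_i-\theta_j=\partial_x\chi_{ij}$ with
$$\|\chi_{ij}\|_{L^2(I)}^2\le (R/N)^2\|\theta_i\|_{L^2(I)}^2\le CR^2N^{-4}h^{-1}.$$
The energy identity for the heat equation gives
$$\int_0^\infty\|e^{\varepsilon t\partial_x^2}\partial_x\chi_{ij}\|_{L^2(I)}^2\,dt\le\frac{\|\chi_{ij}\|_{L^2(I)}^2}{2\varepsilon}.$$
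There are $2nR$ exchanges, each of rate $N\gamma/R$ in macroscopic time. By Itô's isometry and Lemma 1,
$$\mathbb E\|Z\|_{L^2}^2\le CN^2\gamma M^2\,\frac{R^2}{\varepsilon N^4h}\le\frac{CM^2}{\ell}\le C\eta^2.\tag{9}$$

*Step 3: Stability.* On the whole line, $w=U-Z-u^\varepsilon$ solves the equation of Lemma 5(b) with
$$-g=\big[\hat J-f(u^\varepsilon)-B(U-u^\varepsilon)\big]+E+BZ.$$
If $U\in\mathcal O$, the bracket is at most $C(\mathcal E+|U-u^\varepsilon|^2)$ in norm. If $U\notin\mathcal O$, then $|U-u^\varepsilon|\ge c$. Since $|\hat J|\le C(1+|U|)$, the bracket is then at most $C|U-u^\varepsilon|$. In both cases,
$$|g|\le C\big(|U-u^\varepsilon|^{4/3}+\mathcal E+|E|+|Z|\big),\qquad|g|\le C\big(1+|U|+|E|+|Z|\big).$$

Let $y(t)=\|U-u^\varepsilon\|_{L^{4/3}([0,t]\times I)}$. By the periodicity of $U$ and Lemma 5(a), the integral of $|U-u^\varepsilon|^{4/3}$ over $[0,t]\times I'$ is at most $C(y(t)^{4/3}+e^{-1/\varepsilon})$. Lemma 5(b) now yields
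$$y(t)\le C_1\varepsilon^{-5/4}\big(\Delta+y(t)^{4/3}\big),\qquad t\le T,\tag{10}$$
where
$$\Delta=\|U(0)-u_0\|_{L^1(I)}+\|\mathcal E\|_{L^1}+\|E\|_{L^1}+\|Z\|_{L^2}+e^{-1/\varepsilon}(1+\mathcal H/N).$$
By (H2), the first term has expectation at most $C(h+\ell^{-1/2})$. With Lemma 4, (8) and (9), we get
$$\mathbb E\Delta\le C(\eta+e^{-1/\varepsilon}).$$

Suppose that $\Delta<(2C_1)^{-4}\varepsilon^5$. Then (10) excludes the value $y(t)=2C_1\varepsilon^{-5/4}\Delta$. Since $y$ is continuous and $y(0)=0$, it follows that $y(T)\le2C_1\varepsilon^{-5/4}\Delta$. Markov's inequality proves (5).

*Conclusion of the proof of Theorem 1.* Take $\zeta=c\varepsilon^5$ in (5). By (6) and Proposition 1, $U\to u$ in $L^1([0,T]\times I)$ in probability.

For smooth $\varphi$, the process $X_N(t)=\int_I\varphi\,\xi^N(t)$ therefore converges to $X(t)=\int_I\varphi\,u(t)$ in $L^1(0,T)$, in probability. By (7), its drift is bounded by $C_\varphi(1+\mathcal H/N)$. By Lemma 1 and Doob's inequality, the supremum of its martingale part has second moment at most
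$$C_\varphi\gamma M^2R^2/N^2\le C_\varphi/(\gamma^3N)\longrightarrow0.$$
Up to a uniformly vanishing term, $X_N$ is thus Lipschitz with a tight constant. As $X$ is Lipschitz, the convergence is uniform in $t$. The bound $N^{-1}\sum_i|\xi_i|\le C(1+\mathcal H/N)$ allows us to replace the integral by the sum and to pass to continuous $\varphi$. This proves (4). ∎

### 2.2 Proof of the intermediate lemmas

**Proof of Lemma 2.**

*1. Entropy production.* For a density $\mu$ and an exchange $\sigma$, set $d(\mu,\sigma)=\|\sqrt{\mu\circ\sigma}-\sqrt\mu\|_{L^2}$. The Hamiltonian flow and the exchanges preserve Lebesgue measure, and
$$(y-y')(\log y-\log y')\ge4(\sqrt y-\sqrt{y'})^2.$$
This gives the usual entropy inequality
$$\int\mu_s\log\mu_s+\frac{2\gamma}R\int_0^s\sum_\sigma d(\mu_{s'},\sigma)^2\,ds'\le\int\mu_0\log\mu_0,$$
where $\sigma$ runs over the $2nR$ exchanges of the generator. The right side is at most $CN$. Comparison with the Gibbs density proportional to $e^{-\mathcal H}$ shows that $\int\mu_s\log\mu_s\ge-\mathbb E\mathcal H-Cn\ge-CN$.

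Fix one of the two types of exchange, and write $d_k=d(\bar\mu,\sigma_{0,k})$, with $d_0=0$. Since $d(\mu,\sigma)^2$ is convex in $\mu$,
$$\frac1R\sum_{k=1}^Rd_k^2\le\frac C{\gamma N}.$$
Composition with an exchange is an isometry of $L^2$, and $\sigma_{0,m}=\sigma_{0,k}\sigma_{k,m}\sigma_{0,k}$ for $k\notin\{0,m\}$. By translation invariance, $d_m\le2d_k+d_{|m-k|}$. Averaging over $1\le k\le R$ gives $d_m\le C(\gamma N)^{-1/2}$ for $m\le R$. Iterating with $k=R$, we obtain
$$d_m\le C\frac\ell R(\gamma N)^{-1/2}\le Ch\varepsilon^{-1/2}\qquad\text{for }m\le3\ell.\tag{11}$$

*2. Integration by parts.* For $\beta>0$, let $\chi(y)=\max(-1,\min(1,y/\beta))$. Then $|Q|\le\beta+Q\chi(Q)$. Write $g=g_\alpha$ and $\sigma=\sigma_\alpha$. Since $g\circ\sigma=-g$,
$$2\int g\,\chi(Q)\,\bar\mu=\int g\,\big(\chi(Q)-\chi(Q\circ\sigma)\big)\bar\mu+\int g\,\chi(Q\circ\sigma)\,(\bar\mu-\bar\mu\circ\sigma).$$

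By Lemma 1, $\|g\|_{L^2(\bar\mu)}\le CM$. The terms of $Q$ affected by $\sigma$ have total weight at most $C/\ell$, so $\|Q-Q\circ\sigma\|_{L^2(\bar\mu)}\le CM/\ell$. The first integral on the right is thus at most $CM^2/(\beta\ell)$.

In the second one, factor $\bar\mu-\bar\mu\circ\sigma$ as a difference of squares. Since $|g|$ is invariant under $\sigma$, the Cauchy–Schwarz inequality and (11) bound this integral by
$$2\|g\|_{L^2(\bar\mu)}\,d(\bar\mu,\sigma)\le C\eta.$$
We sum over $\alpha$, choose $\beta=M\ell^{-1/2}$ and use (6). ∎

**Proof of Lemma 3.** We may assume that $\|\psi\|=1$. Let $Y=\langle p_i\psi(r_i)\rangle$.

*1. The drift of $Y$.* We have
$$\mathcal A\big(p_i\psi(r_i)\big)=\psi(r_i)V'(r_{i+1})-\psi(r_i)V'(r_i)+p_i^2\psi'(r_i)-p_ip_{i-1}\psi'(r_i).$$
Consider the identities
$$\begin{aligned}
\langle\psi(r_i)V'(r_{i+1})\rangle-\langle\psi\rangle P&=\sum\theta_i\theta_j\,\psi(r_i)\big(V'(r_{i+1})-V'(r_j)\big),\\
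\langle p_i^2\psi'(r_i)\rangle-\langle p^2\rangle\langle\psi'\rangle&=\sum\theta_i\theta_j\,p_i^2\big(\psi'(r_i)-\psi'(r_j)\big),\\
\langle p_ip_{i-1}\psi'(r_i)\rangle-v^2\langle\psi'\rangle&=\sum\theta_i\theta_j\,p_i\psi'(r_i)(p_{i-1}-p_j)\\
&\quad+\sum\theta_i\theta_j\theta_k\,p_ip_j\big(\psi'(r_i)-\psi'(r_k)\big),\\
Y-v\langle\psi\rangle&=\sum\theta_i\theta_j\,p_i\big(\psi(r_i)-\psi(r_j)\big).
\end{aligned}$$
In the double sums, the terms with $j=i$ have total weight at most $C/\ell$, so they are negligible. Every other term is odd under the exchange of the two coordinates appearing in the difference. All four right sides are therefore negligible by Lemma 2.

The same is true of the odd sum
$$\mathcal SY=\frac\gamma R\sum_i\sum_{|k|\le R}\theta_i\Big[(p_{i+k}-p_i)\psi(r_i)+p_i\big(\psi(r_{i+k})-\psi(r_i)\big)\Big].$$
Consequently, $\mathcal LY-\mathcal V[\psi]$ and $Y-v\langle\psi\rangle$ are negligible.

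An exchange between $i$ and $j$ changes $Y$ by at most $C(\theta_i+\theta_j)(1+e_i+e_j)$. By Lemma 1, the quadratic variation of $Y$ over a unit time has $\bar{\mathbb E}$-mean at most $CM^2/\ell\le C\eta^2$. Dynkin's formula on $[s,s+1]$ gives
$$\int_s^{s+1}\mathcal V[\psi]\,ds'=\Big[v\langle\psi\rangle\Big]_s^{s+1}+\mathcal R,\qquad\bar{\mathbb E}|\mathcal R|\le C\eta.\tag{12}$$

*2. The local averages vary slowly.* Let
$$\mathbf a=\big(\langle p\rangle,\langle p^2\rangle,\langle\psi\rangle,\langle\psi'\rangle,\langle V'\rangle,\langle V'\psi\rangle\big),\qquad\omega=\sup_{s\le s'\le s+1}|\mathbf a(s')-\mathbf a(s)|.$$
Each component of $\mathbf a$ is the average $\langle\phi\rangle$ of a function of one coordinate, with $|\phi(0)|\le C$ and $|\phi'(y)|\le C(1+|y|)$. According to the type of that coordinate, $\mathcal A\langle\phi\rangle$ equals
$$\big\langle\phi'(r_i)(p_i-p_{i-1})\big\rangle\qquad\text{or}\qquad\big\langle\phi'(p_i)(V'(r_{i+1})-V'(r_i))\big\rangle.$$
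These are odd sums, and so is $\mathcal S\langle\phi\rangle$. The quadratic variation is bounded as for $Y$. By Doob's inequality, $\bar{\mathbb E}\,\omega\le C\eta$.

Both $\mathcal V[\psi]$ and $v\langle\psi\rangle$ are fixed polynomials in $\mathbf a$. Suppose that $U\in\mathcal O$ at time $s$, so that $|\mathbf a(s)|\le C$. If $\omega\le1$, then (12) gives $|\mathcal V[\psi](s)|\le C\omega+|\mathcal R|$. If $\omega>1$, then $|\mathcal V[\psi](s)|\le C\le C\omega$. Taking expectations concludes the proof. ∎

**Proof of Lemma 4.** We work on the event $U\in\mathcal O$, where $P$, $v$ and $\Theta$ are bounded. Let $\mathrm{id}(r)=r$. By (H1),
$$\langle V\rangle-V(\langle r\rangle)\le C\big(\langle r^2\rangle-\langle r\rangle^2\big)\le C\big\langle(V'-P)r\big\rangle=C\big(\Theta-\mathcal V[\mathrm{id}]\big).$$
Since $\mathcal O$ is a compact subset of $\mathcal U$,
$$c\le\langle e\rangle-\tfrac12v^2-V(\langle r\rangle)=\tfrac12\Theta+\langle V\rangle-V(\langle r\rangle)\le C\big(\Theta+|\mathcal V[\mathrm{id}]|\big).$$
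There are thus two cases. Either $|\mathcal V[\mathrm{id}]|\ge c$, and then $\mathcal E\le C|\mathcal V[\mathrm{id}]|$. Or $(P,\Theta)$ belongs to a fixed compact rectangle $\mathcal K\subset\mathbb R\times(0,\infty)$.

For $\lambda\in\mathcal K$ and $g\in\{\mathrm{id},V\}$, let $\psi_{\lambda,g}$ be the solution of Stein's equation given by Lemma 6 in Appendix A. In the second case, average that equation over the box, with $\lambda=(P,\Theta)$. This gives
$$\langle g\rangle-\nu_\lambda(g)=\mathcal V[\psi_{\lambda,g}].$$
Since $\langle e\rangle=v^2/2+\Theta/2+\langle V\rangle$, we deduce that
$$|U-\Xi(P,v,\Theta)|\le\mathcal V^*,\qquad\mathcal V^*=\sum_{g\in\{\mathrm{id},V\}}\ \sup_{\lambda\in\mathcal K}|\mathcal V[\psi_{\lambda,g}]|.$$
Both points lie in a fixed compact subset of $\mathcal U$, on which $\tau$ is Lipschitz, and $\tau(\Xi(P,v,\Theta))=P$. Hence in both cases
$$\mathcal E\le C\big(|\mathcal V[\mathrm{id}]|+\mathcal V^*\big).$$

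Every smooth function $F$ on a rectangle satisfies
$$\sup_{\mathcal K}|F|\le C\int_{\mathcal K}\big(|F|+|\partial_1F|+|\partial_2F|+|\partial_1\partial_2F|\big)\,d\lambda.$$
We apply this to $F(\lambda)=\mathcal V[\psi_{\lambda,g}]$. As $\mathcal V$ is linear in $\psi$, Lemmas 3 and 6 give $\bar{\mathbb E}[\mathcal V^*\mathbf 1_{U\in\mathcal O}]\le C\eta$. ∎

## 3 The viscous system

This section contains the proof of Lemma 5. Norms are taken on the whole line.

*1. Estimates that ignore hyperbolicity.* Let $B(t,x)$ be any measurable matrix field bounded by $\sup_{\mathcal O}|Df|$. Let $G(t,s)$ be the evolution operator of
$$\partial_tz+\partial_x(Bz)=\varepsilon\,\partial_x^2z.$$
Let $\rho>0$ be a weight such that $\log\rho$ is $\varepsilon^{-1}$-Lipschitz. For $m\in\{0,1\}$ and $(q,q')\in\{(1,1),(1,4/3),(\infty,\infty)\}$, we claim that
$$\|\rho\,G(t,s)\partial_x^mz\|_{q'}\le Ce^{C_*(t-s)/\varepsilon}\big(\varepsilon(t-s)\big)^{-\frac12(m+\frac1q-\frac1{q'})}\|\rho z\|_q,\tag{13}$$
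where $C$ and $C_*$ depend only on $\sup_{\mathcal O}|Df|$.

By scaling we may take $\varepsilon=1$. Then $\rho(x)\le e^{|x-y|}\rho(y)$, and Young's inequality shows that the heat semigroup $H_t$ satisfies (13), for all $q\le q'$. We iterate Duhamel's formula
$$G(t,s)=H_{t-s}-\int_s^tH_{t-s'}\,\partial_x\,B(s')\,G(s',s)\,ds'.$$
Each iteration is a time convolution with $Ce^{Ct}t^{-1/2}$, and the singularity of the first term has exponent at most $5/8$. Summing the series proves (13).

The function $u^\varepsilon-u_*$ solves an equation of this type, with $B=\int_0^1Df(u_*+\alpha(u^\varepsilon-u_*))\,d\alpha$. Taking $\rho=e^{\pm x/\varepsilon}$ in (13) gives
$$|u^\varepsilon(t,x)-u_*|\le Ce^{(a+C_*t-|x|)/\varepsilon}.$$
This proves (a), with $K_0=4(a+C_*T+2)$.

*2. The uniform $L^1$ estimate.* From now on $B=Df(u^\varepsilon)$. Let $z$ be smooth and compactly supported. For small $\alpha$, the function $u^\varepsilon(s)+\alpha z$ has total variation less than $\delta_0$. By Proposition 1,
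$$z_\alpha(t)=\alpha^{-1}\big(S^\varepsilon_{t-s}(u^\varepsilon(s)+\alpha z)-u^\varepsilon(t)\big)$$
satisfies $\|z_\alpha(t)\|_1\le C_0\|z\|_1$.

It solves the linear equation with coefficient $B_\alpha=\int_0^1Df(u^\varepsilon+\alpha'\alpha z_\alpha)\,d\alpha'$. For fixed $\varepsilon$, (13) shows that $z_\alpha$ is bounded uniformly in $\alpha$. Hence $B_\alpha\to B$ uniformly as $\alpha\to0$, and Duhamel's formula gives $z_\alpha(t)\to G(t,s)z$ uniformly. By Fatou's lemma and density,
$$\|G(t,s)\|_{L^1\to L^1}\le C_0.\tag{14}$$

If $t-s>\varepsilon$, write
$$G(t,s)=G(t,t-\varepsilon/2)\,G(t-\varepsilon/2,s+\varepsilon/2)\,G(s+\varepsilon/2,s).$$
Use (14) for the middle factor, and (13) with $\rho=1$ for the other two. Together with (13) for $t-s\le\varepsilon$, this gives, for $m\in\{0,1\}$,
$$\|G(t,s)\partial_x^m\|_{L^1\to L^{4/3}}\le k(t-s),\qquad k(t)=C\big(\varepsilon\min(t,\varepsilon)\big)^{-5/8}.$$
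Since $\frac58\cdot\frac43<1$, we have $\|k\|_{L^{4/3}(0,T)}\le C\varepsilon^{-5/4}$.

*3. Proof of (b).* In the formula
$$w(t)=G(t,0)w(0)+\int_0^tG(t,s)\,\partial_xg(s)\,ds,$$
split $w(0)$ and $g$ into their restrictions to $I'$ and to its complement. By Young's inequality in time with the kernel $k$, the restrictions to $I'$ contribute the first term of (b).

For the complement, use (13) with $\rho(x)=\exp(-(|x|-K/2)_+/\varepsilon)$, which equals one on $I$. By periodicity,
$$\|\rho\,\mathbf 1_{\mathbb R\setminus I'}\,g(s)\|_1\le Ce^{-K/(4\varepsilon)}\|g_1(s)\|_{L^1(I)},$$
and similarly for $w(0)$. Young's inequality then produces the factor
$$C\varepsilon^{-5/8}e^{(C_*T-K/4)/\varepsilon}\le Ce^{-1/\varepsilon},$$
which gives the second term of (b). ∎

## 4 Large energies

We now prove Lemma 1. The exchanges disperse a large energy shared by nearby coordinates, but only displace one carried by a single coordinate. The Hamiltonian flow turns the second situation into the first. We capture this by adding an equipartition term to a quadratic function of the energies, as is done in hypocoercivity [13].

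*1. A Lyapunov function.* Index the $2n$ coordinates by $\alpha$, and let $i(\alpha)$ be the site of $\alpha$. Let $q_\alpha$ be the energy of that coordinate, namely $p_i^2/2$ or $V(r_i)$. For $\vartheta\in(0,1]$, set $w(k)=e^{-\vartheta|k|}$, with the distance of the ring. Put $\tilde e_i=R^{-1}\sum_{|k|\le R}e_{i+k}$ and
$$D_1=\sum_\alpha q_\alpha^2,\qquad D_2=\sum_{\alpha\ne\alpha'}w\big(i(\alpha)-i(\alpha')\big)q_\alpha q_{\alpha'},\qquad D_3=\sum_i\tilde e_i^{\,2}.$$
Note that $D_1\asymp\sum_ie_i^2$ and $D_1+D_2=\sum_{i,j}w(i-j)e_ie_j$.

The energy current $J_i^e$, the third component of $J_i$, satisfies $|J_i^e|\le C(e_i+e_{i+1})$. Summation by parts gives
$$\mathcal A(D_1+D_2)\le C\vartheta(D_1+D_2).$$
Clearly $\mathcal SD_1=0$. For $\alpha\ne\alpha'$, each of the two coordinates has at least $R$ exchange partners other than the second one. Thus
$$\mathcal S(q_\alpha q_{\alpha'})\le-2\gamma\,q_\alpha q_{\alpha'}+\gamma\big(\tilde e_{i(\alpha)}q_{\alpha'}+q_\alpha\tilde e_{i(\alpha')}\big).$$
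Since $\sum_kw(k)\le C/\vartheta$, we obtain
$$\mathcal L(D_1+D_2)\le C_2\vartheta(D_1+D_2)-2\gamma D_2+C_2\gamma\vartheta^{-1}(D_1D_3)^{1/2}.\tag{15}$$

Next let $\Psi=\sum_i(p_ir_i^3-p_i^3r_i)$, so that $|\Psi|\le CD_1$. The drift $\mathcal A\Psi$ contains the terms
$$-\sum_i\big(V'(r_i)r_i^3+p_i^4\big)\le-cD_1.$$
Each remaining term is bounded by a constant times a monomial of degree four in the absolute values of the coordinates at sites $i-1,i,i+1$, which involves at least two different coordinates. By Cauchy–Schwarz, these terms sum to at most $C(D_1D_2)^{1/2}$.

The same bound holds for the terms of $\mathcal S\Psi$ that involve a single site. After exchanging the order of summation, the other terms of $\mathcal S\Psi$ are at most
$$\frac{C}R\sum_i\sum_{|k|\le R}\big(|r_i|^3|p_{i+k}|+|p_i|^3|r_{i+k}|\big)\le C\sum_ie_i^{3/2}\,\tilde e_i^{1/2}\le CD_1^{3/4}D_3^{1/4}.$$
Young's inequality gives, with constants independent of $\gamma$ and $\vartheta$,
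$$\mathcal L\Psi\le-c_3D_1+C_3(D_2+D_3).\tag{16}$$

Choose $\beta$ to be a small multiple of $\gamma$, so that $\beta C_3\le\gamma/2$ and $\beta|\Psi|\le D_1$. Then choose $\vartheta$ to be a small multiple of $\gamma$, so that $C_2\vartheta\le\min(\gamma/2,\beta c_3/4)$. The function $F=D_1+D_2+\beta\Psi$ is nonnegative, and (15) and (16) imply
$$\mathcal LF\le-c\gamma D_1+C\gamma^{-1}D_3.$$
At time zero, $\mathbb ED_1\le CN$ and $\mathbb EF\le CN/\gamma$. Writing $\mathcal I_j=\int_0^{NT+1}\mathbb ED_j\,ds$, we conclude that
$$\mathcal I_1\le C\gamma^{-2}(N+\mathcal I_3).\tag{17}$$

*2. The energy averaged over the range of the exchanges.* For $k\in\frac{2\pi}n\mathbb Z\cap(-\pi,\pi]$, let $\hat e(k)=\sum_je^{-\mathrm ikj}e_j$, and define $\widehat{J^e}(k)$ likewise. Set
$$m(k)=\frac{2\gamma}R\sum_{j=1}^R(1-\cos jk)\ge c\gamma\min(R^2k^2,1).$$
By (1), $\mathcal L\hat e=(e^{-\mathrm ik}-1)\widehat{J^e}-m\hat e$. The sum of the squared jumps of $\hat e$, weighted by their rates, is at most $2mD_1$. Therefore, for $k\ne0$,
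$$\mathcal L|\hat e|^2\le-m|\hat e|^2+\frac{k^2}m|\widehat{J^e}|^2+2mD_1.$$
Integrating over $[0,NT+1]$ gives
$$\int\mathbb E|\hat e|^2ds\le\frac{\mathbb E|\hat e|^2\big|_{s=0}}m+\frac{k^2}{m^2}\int\mathbb E|\widehat{J^e}|^2ds+2\mathcal I_1.\tag{18}$$

By Parseval's identity, $D_3=n^{-1}\sum_k\pi(k)|\hat e(k)|^2$, where the multiplier $\pi\ge0$ satisfies
$$\pi(k)\le C\min\big(1,(Rk)^{-2}\big),\qquad n^{-1}\sum_k\pi(k)\le3/R.$$
Let $k_0=\Lambda/(\gamma^2R^2)$ for a constant $\Lambda\ge1$. By (6), $k_0\le1/R$ for large $N$.

There are at most $C\Lambda/(\gamma\varepsilon)$ modes with $|k|\le k_0$, and for these we use $|\hat e|\le\mathcal H$. For $|k|>k_0$ we use (18), together with
$$\frac1{m(k)}\le C\gamma^3R^2,\qquad\frac{k^2\pi(k)}{m(k)^2}\le C\Big(\frac{\gamma^2}{\Lambda^2}+\frac1{\gamma^2R^2}\Big),\qquad\frac1n\sum_k|\widehat{J^e}|^2\le CD_1.$$
This gives
$$\mathcal I_3\le\frac{C\Lambda N^2}{\gamma\varepsilon}+C\gamma^3R^2N+C\Big(\frac{\gamma^2}{\Lambda^2}+\frac1{\gamma^2R^2}+\frac1R\Big)\mathcal I_1.$$

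Insert this in (17). Since $\gamma^2R\to\infty$, the term in $\mathcal I_1$ can be absorbed once $\Lambda$ is fixed large enough. As $\gamma R^2\le C\varepsilon N$, we obtain $\mathcal I_1\le CN^2/(\gamma^3\varepsilon)$. Dividing by $n(NT+1)$ proves Lemma 1. ∎

## Appendix A. Stein's equation for the Gibbs measure

Let $\mathcal K\subset\mathbb R\times(0,\infty)$ be a compact rectangle. For $\lambda=(\lambda_1,\lambda_2)\in\mathcal K$, set $\Phi(r)=(V(r)-\lambda_1r)/\lambda_2$, and let $\nu_\lambda$ be the probability measure with density proportional to $e^{-\Phi}$.

**Lemma 6.** *For $g\in\{\mathrm{id},V\}$, the equation*
$$\lambda_2\psi'-(V'-\lambda_1)\psi=g-\nu_\lambda(g)\tag{19}$$
*has a solution $\psi=\psi_{\lambda,g}$ which is smooth in $(\lambda,r)$ and satisfies, uniformly on $\mathcal K$,*
$$\|\psi\|+\|\partial_{\lambda_1}\psi\|+\|\partial_{\lambda_2}\psi\|+\|\partial_{\lambda_1}\partial_{\lambda_2}\psi\|\le C.$$

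**Proof.** Let $\tilde g$ be continuous with polynomial growth. The equation $\lambda_2y'-(V'-\lambda_1)y=\tilde g$ has a solution of polynomial growth if and only if $\nu_\lambda(\tilde g)=0$, and this solution is
$$y(r)=\frac1{\lambda_2}\int_{-\infty}^re^{\Phi(r)-\Phi(z)}\tilde g(z)\,dz=-\frac1{\lambda_2}\int_r^\infty e^{\Phi(r)-\Phi(z)}\tilde g(z)\,dz.\tag{20}$$
By (H1), $\Phi(r+z)-\Phi(r)\ge(cr-C)z+cz^2$ for $r,z\ge0$, and a symmetric bound holds for $r,z\le0$. Use the second formula in (20) for $r\ge0$ and the first for $r\le0$. This shows that
$$|\tilde g|\le(1+|r|)^j\quad\Longrightarrow\quad|y|\le C(1+|r|)^{j-1}.\tag{21}$$

Now let $g$ be any smooth function with $|g'|\le C(1+|r|)$, and let $\psi$ be the solution of (19) given by (20). By (21), $|\psi|\le C(1+|r|)$. The derivative $\psi'$ has polynomial growth and solves
$$\lambda_2\psi''-(V'-\lambda_1)\psi'=g'+V''\psi.$$
The right side grows at most linearly, so $\psi'$ is bounded by (21). The same equation then gives $|\psi''|\le C(1+|r|)$. Thus $\|\psi\|\le C$.

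Differentiation under the integral in (20) shows that $\psi_{\lambda,g}$ is smooth in $\lambda$, with derivatives of polynomial growth in $r$. Differentiating (19), we see that $\partial_{\lambda_1}\psi$, $\partial_{\lambda_2}\psi$ and $\partial_{\lambda_1}\partial_{\lambda_2}\psi$ solve (19) with $g$ replaced respectively by
$$-\psi,\qquad-\psi',\qquad-\partial_{\lambda_2}\psi-\partial_{\lambda_1}\psi'.$$
The previous paragraph applies to these three functions in turn, and this completes the proof. ∎
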